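\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\ol}{\overline}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}

\title[Recovery of a Time-Dependent Non-Trapping Metric]{H\"older Stable Recovery of a Time-Dependent Metric and Electromagnetic Potentials in the Schr\"odinger Equation on Non-Trapping Manifolds}
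\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of a metric, a magnetic potential and an electric potential, all depending smoothly on time and space, from the Dirichlet-to-Neumann map of the Schr\"odinger equation on a compact manifold of dimension $n\geq2$. Suppose that two such systems agree to infinite order at one instant, and that the metric of one of them is non-trapping at each time. We prove that their difference is then controlled by the data, up to gauge, with every H\"older exponent less than one. Conjugate points and non-convex boundaries are allowed, and neither injectivity of the ray transform nor lens rigidity is assumed. For uniqueness, it suffices instead that both systems be stationary during some interval of time.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the Problem}
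Fix $T>0$ and a smooth compact connected manifold $M$ of dimension $n\geq2$ with non-empty boundary. A \emph{system} is a triple $c=(g,A,q)$, consisting of a Riemannian metric $g(t)$, a real $1$-form $A(t)$ and a real function $q(t)$, all smooth on $[0,T]\times M$. Put $d_A=d+iA$, $\Delta_{g,A}=-d_A^*d_A$ and
\[
P_c=i\p_t+\tfrac i4\tr_g(\p_tg)+\Delta_{g,A}+q .
\]
The second term makes the evolution unitary for the moving volume $dV_{g(t)}$. It is absent when $g$ is stationary. For smooth $f$ vanishing near $t=0$, the problem
\begin{equation}\label{ibvp}
P_cu=0\ \text{ in }(0,T)\times M,\qquad u=f\ \text{ on }(0,T)\times\p M,\qquad u(0,\cdot)=0
\end{equation}
has a unique solution in $C([0,T];H^2(M))\cap C^1([0,T];L^2(M))$. The Dirichlet-to-Neumann (D-to-N) map gives its flux density,
\[
\Lambda_cf=(d_Au)(\mathbf n)\,d\sigma_g,
\]
where $\mathbf n$ and $d\sigma_g$ are the outward unit normal and the surface measure of $g(t)$.

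A \emph{gauge transformation} $G=(\Phi,\phi)$ consists of a smooth family of diffeomorphisms $\Phi_t$ of $M$ which fix $\p M$ pointwise, and a smooth function $\phi:[0,T]\times M\to\R/2\pi\Z$ which vanishes on $[0,T]\times\p M$. With $Z=(d\Phi_t)^{-1}\p_t\Phi_t$, it acts by $G^*u=e^{-i\phi}\Phi^*u$ and
\begin{equation}\label{gauge}
G^*c=\Big(\Phi^*g,\ \ \Phi^*A-\tfrac12Z^\flat+d\phi,\ \ \Phi^*q-(\Phi^*A)(Z)+\tfrac14|Z|^2-\p_t\phi\Big),
\end{equation}
where $Z^\flat$ and $|Z|$ refer to $\Phi^*g$. We have $\Lambda_{G^*c}=\Lambda_c$ (see Section \ref{s2}), and we call $c$ and $G^*c$ gauge equivalent. The problem is to recover $c$ stably from $\Lambda_c$, up to this equivalence.

\subsection{History of the Problem}
For stationary systems, the boundary control method gives uniqueness in any geometry \cite{BK,KKLM,KOP}. H\"older stability was obtained on simple manifolds in \cite{BD,Be}, and on manifolds with hyperbolic trapping and no conjugate points in \cite{AG}. For the wave equation, certain caustics were allowed in \cite{BZ}. The boundary control method depends on unique continuation. This holds for lower order terms of Gevrey class $2$ in time \cite{FLL}, but can fail for smooth complex potentials \cite{LZ}. In the hyperbolic case the corresponding difficulty was overcome in \cite{AFO} under curvature bounds.

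For time-dependent potentials in Euclidean domains, uniqueness is due to Eskin \cite{E}, logarithmic stability was shown in \cite{CKS,BA}, and H\"older stability in \cite{KS}. Our starting point is the paper of Kian and Tetlow \cite{KT}, who proved H\"older stability when the metric is known, stationary and simple. Connections on vector bundles were considered in \cite{Te}. Recently Jia \cite{J1,J2} recovered time-dependent metrics and potentials on $\R^n$, stationary and Euclidean outside a compact subset of space-time, from the scattering map. His results assume convexity or curvature conditions.

On manifolds, these results for time-dependent coefficients reduce the problem to integral geometry at each fixed time. Such a reduction cannot give H\"older stability for all non-trapping metrics. On a surface with conjugate points, singularities cancel in the geodesic ray transform \cite{MSU}, and its inversion is not H\"older stable in any Sobolev norms \cite{KRS}. In this paper we remove all conditions on conjugate points, convexity and curvature, and we recover the time-dependent metric together with the potentials.

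\subsection{Main Results}
We write $\norm{\Lambda_{c_1}-\Lambda_{c_2}}$ for the supremum of $|\int_0^T\!\int_{\p M}\ol{f'}\,(\Lambda_{c_1}-\Lambda_{c_2})f\,dt|$ over smooth $f,f'$ of $C^3$ norm at most one, vanishing near $t=0$ and near $t=T$ respectively. This is dominated by a multiple of the operator norm used in \cite{KT}. We use the matching condition
\begin{equation}\label{match}
\p_t^mc_1(t_*,\cdot)=\p_t^mc_2(t_*,\cdot)\quad\text{for all }m\geq0,
\end{equation}
at a single time $t_*\in[0,T]$. It holds, for example, for two perturbations of one system which are switched on after time $0$. Non-trapping systems are defined in Definition \ref{d1}.

\begin{theorem}\label{T1}
(Uniqueness): Let $c_1,c_2$ be systems, with $c_1$ non-trapping. Assume either that \eqref{match} holds for some $t_*$, or that $c_1$ and $c_2$ are both independent of $t$ on some non-empty open interval. If $\Lambda_{c_1}=\Lambda_{c_2}$, then $c_1$ and $c_2$ are gauge equivalent.
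\end{theorem}

\begin{theorem}\label{T2}
(Stable Recovery of the Metric and the Potentials): Let $\K$ and $\mathcal B$ be sets of systems which are compact in the $C^\infty$ topology, and suppose that the members of $\K$ are non-trapping. For every $t_*\in[0,T]$, $l\geq0$ and $\alpha\in(0,1)$ there is $C>0$ with the following property. If $c_1\in\K$ and $c_2\in\mathcal B$ satisfy \eqref{match}, then for some gauge transformation $G$,
\[
\norm{G^*c_2-c_1}_{C^l([0,T]\times M)}\leq C\norm{\Lambda_{c_1}-\Lambda_{c_2}}^\alpha .
\]
\end{theorem}

\begin{theorem}\label{T3}
(Stable Recovery of the Potentials for a Known Metric): In Theorem \ref{T2}, suppose also that $g_1=g_2$ and $\dv A_1=\dv A_2$. Then
\[
\norm{A_1-A_2}_{C^l([0,T]\times M)}+\norm{q_1-q_2}_{C^l([0,T]\times M)}\leq C\norm{\Lambda_{c_1}-\Lambda_{c_2}}^\alpha .
\]
\end{theorem}

Nothing is assumed about the geodesics of $g_2$. The two systems need not be close, and they need not agree on $\p M$. On the other hand, condition \eqref{match} is not needed in \cite{KT}, where the ray transform is injective. We do not remove it here, except in the second case of Theorem \ref{T1}.

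The proof uses the time dependence instead of freezing it. A perturbation which vanishes to infinite order at $t_*$, but not on an interval, must grow at arbitrarily large exponential rates. A particle whose speed is comparable to such a rate sees an attenuated ray transform, and the attenuation becomes as strong as we wish when the speed is lowered. This separates the contributions of conjugate points. Wavelengths which are too short for these particles are detected by backscattering. We join the two regimes by a defect measure, which we read as a measure on collisions between pairs of classical particles.

Several ingredients come from earlier work. That attenuation can prevent cancellation between two conjugate points was shown in \cite{MSU,HMS}; a fixed attenuation does not suffice for three. Semiclassical time scales are used as in \cite{Le,BGT}, and defect measures are due to G\'erard and Tartar \cite{G,Ta}. Lemma \ref{near} is a microlocal form of the Euclidean estimates for density functions in \cite{CHP}. The passage to the nonlinear problem follows \cite{CDS,SU1,SU2}.

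Section \ref{s2} introduces the linearized problem and its gauge. In Section \ref{s3} we construct high frequency solutions and study their products. Section \ref{s4} contains the main compactness argument, from which the linear estimate is deduced in Section \ref{s5}. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{s6}, and Theorem \ref{T1} in Section \ref{s7}.

\section{Notations}\label{s2}

\begin{definition}\label{d1}
A metric on $M$ is non-trapping if the geodesic equation has no non-constant solution $\R\to M$; solutions are allowed to touch $\p M$. A system is non-trapping if $g(t)$ is non-trapping for every $t\in[0,T]$.
\end{definition}

We identify vectors and covectors by means of the metric. Fix $\K$ as in Theorem \ref{T2}. Let $N$ be the double of $M$, and extend the members of $\K$ to $[0,T]\times N$, continuously in the $C^\infty$ topology. Choose collar neighbourhoods
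\[
M\Subset M'\Subset M''\Subset\Omega\Subset\Omega',
\]
with $M',M''$ closed and $\Omega,\Omega'$ open. If $\Omega'$ is thin enough, there is $\ell$ such that every geodesic of $g(t)$ in $\ol{\Omega'}$ has length at most $\ell$, for all $t$ and all $c\in\K$. Otherwise a limit of such geodesics would contradict Definition \ref{d1}.

For one of these metrics, a \emph{passage} is a unit speed geodesic $[0,L]\to\ol{\Omega'}$ with ends on $\p\Omega'$. Its lift to $S^*N$ is injective. Hence it has a \emph{flow box}, that is, coordinates $(y,z)$ on a neighbourhood in $S^*N$, with $-\eps<y<L+\eps$ and $|z|<3$, in which the geodesic vector field is $\p_y$ and the passage is $z=0$. We take the box so thin that its points with $y\leq\eps$ or $y\geq L-\eps$ lie over $N\setminus\ol\Omega$. Finitely many of the sets $\{|z|<1\}$ cover $S^*\ol\Omega$.

We define the Hermitian form
\[
B_c(u,v)=\int_0^T\!\!\int_ML_c(u,v)\,dV_gdt,\qquad
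L_c(u,v)=\tfrac i2(\bar v\,\p_tu-u\,\p_t\bar v)-\pair{d_Au,\ol{d_Av}}_g+qu\bar v .
\]
If $u$ vanishes near $t=0$ and $v$ near $t=T$, integration by parts gives
\begin{equation}\label{green}
B_c(u,v)=\int_0^T\!\!\int_M\bar v\,P_cu\,dV_gdt-\int_0^T\!\!\int_{\p M}\bar v\,(d_Au)(\mathbf n)\,d\sigma_gdt .
\end{equation}
Using $\Phi^*(\p_tu)=(\p_t-Z)\Phi^*u$ and completing the square, one finds
\begin{equation}\label{inv}
B_{G^*c}(G^*u,G^*v)=B_c(u,v).
\end{equation}
Thus $G^*$ maps solutions to solutions, and $\Lambda_{G^*c}=\Lambda_c$.

For a triple $F=(F_2,F_1,F_0)$ of real symmetric tensors of orders $2,1,0$, the derivative of $B_c$ in the direction $F$ is
\begin{equation}\label{lin}
\begin{split}
B'_F(u,v)=\iint\Big(&F_2(d_Au,\ol{d_Av})-iuF_1(\ol{d_Av})+i\bar vF_1(d_Au)\\
&+F_0u\bar v+\tfrac12(\tr_gF_2)L_c(u,v)\Big)dV_gdt .
\end{split}
\end{equation}
We extend $F$ by zero to $N$, and use the same formula for any triple of distributions on $N$. We call $F$ \emph{flat} if it vanishes to infinite order at $t=0$. The linearized data are measured by the non-decreasing function
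\[
E_F(t)=\sup|B'_F(u,v)| .
\]
Here $u,v$ range over the smooth solutions of $P_cu=P_cv=0$ on $[0,T]\times M$ of $C^3$ norm at most one, with $u=0$ near time $0$ and $v=0$ for times near $[t,T]$. Note that $E_F(t)$ involves $F$ only on $[0,t]$.

Let $\mathcal L$ be the Lie derivative, and put $d_2w=\mathcal L_wg$ and $d_1\phi=d\phi$. The linearization of \eqref{gauge} is
\[
\mathcal D(w,\phi)=\big(d_2w,\ \ \mathcal L_wA-\tfrac12(\p_tw)^\flat+d_1\phi,\ \ \mathcal L_wq-A(\p_tw)-\p_t\phi\big).
\]
Differentiating \eqref{inv} on $N$ shows that
\begin{equation}\label{lininv}
B'_{\mathcal D(w,\phi)}(u,v)=0
\end{equation}
if $u,v$ are smooth, vanish for early and late times respectively, and solve the equation near $\supp(w,\phi)$. By density this also holds for distributions $w,\phi$. We fix this gauge without losing control of supports.

\begin{lemma}\label{left}
For $i=1,2$ there are operators $\Pi_i=\Pi_i(t)$ on $N$, depending smoothly on $g(t)$, such that:
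\begin{enumerate}
\item $\Pi_id_iw=w$ for every distribution $w$ supported in $\Omega$;
\item $\Pi_i-(d_i^*d_i+\psi)^{-1}d_i^*$ is smoothing, where $\psi\geq0$ is a fixed smooth function;
\item $\Pi_2$ takes distributions supported in $M$ to distributions supported in $M'$, and $\Pi_1$ takes those supported in $M'$ to those supported in $M''$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $d=d_2$; the other case is the same and simpler. Take $\psi\not\equiv0$ supported outside $\ol\Omega$. A Killing field vanishing on an open set is zero, so the elliptic operator $d^*d+\psi$ is invertible. The operator $(d^*d+\psi)^{-1}d^*$ satisfies (1). Split it as $\Pi'+\Pi''$, where the kernel of $\Pi'$ is supported very near the diagonal and $\Pi''$ is smoothing.

For $F=dw$, the tensor $2\nabla_i\nabla_jw_k$ equals $\nabla_iF_{jk}+\nabla_jF_{ik}-\nabla_kF_{ij}$ plus a curvature term linear in $w$. Hence $(w,\nabla w)$ solves a linear ordinary differential equation along any curve, with a source determined by $F$. For each $x\in N$ choose a thin embedded tube which starts outside $\ol\Omega$, contains $x$, and avoids $M$ if $x\notin M$. Given any $F$, solve this equation along the tube with zero initial data, after cutting off the source near the initial end. Patch the resulting fields by a fine partition of unity. This gives an operator $\mathcal J$, continuous on distributions, such that $\mathcal Jdw=w$ if $\supp w\subset\Omega$, and such that $\mathcal JF$ is supported very near $M$ if $\supp F\subset M$.

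Now $\Pi_2=\Pi'+\Pi''d\mathcal J$ satisfies (1) and (2). If $\supp F\subset M$, then $\Pi_2F=\Pi'F+\mathcal JF-\Pi'd\mathcal JF$, which gives (3).
\end{proof}

For $F$ smooth on $[0,t_1]\times M$ we put
\begin{equation}\label{red}
w=\Pi_2F_2,\qquad\phi=\Pi_1\big(F_1-\mathcal L_wA+\tfrac12(\p_tw)^\flat\big),\qquad F^\circ=F-\mathcal D(w,\phi).
\end{equation}
Then $F^\circ$ is smooth in $t$ with values in $L^2(N)$, is supported in $M''$, and satisfies $\Pi_2F_2^\circ=0$ and $\Pi_1F_1^\circ=0$. It is flat if $F$ is.

\section{Geometric Optics Solutions}\label{s3}

In this section and the next we fix sequences $c_j\in\K$, $t_j\in(0,T)$ and $h=h_j\to0$. We assume that $\min(t_j,T-t_j)/h_j\to\infty$ and that $g_j(t_j)$ converges in $C^\infty$. Geodesics and norms refer to the limit metric. We introduce the time variable $s$ by
\[
t=t_j+hs/2,\qquad X=(s,x)\in\R\times N .
\]
On bounded intervals of $s$, the operator $-\frac{h^2}2P_{c_j}$ is semiclassical, with principal symbol $\sigma+\frac12|\xi|^2_{g_j(t_j)}$. The time dependence enters only its lower order terms. A \emph{trajectory} is an integral curve $\gamma(s)=(x(s),\xi(s))$ of the Hamiltonian $\frac12|\xi|^2$. Its speed is $|\xi|$, and we identify it with $\gamma(0)\in T^*N$.

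Let $U(s)$ be the unitary propagator of $P_{c_j}$ on $N$, starting from $s=0$. For $b\in C_0^\infty(T^*N)$ let $u_b(X,Y)$, $Y\in N$, be the kernel of $U(s)\Op_h(b)$, and put
\[
G_b(X,X')=\int_Nu_b(X,Y)\ol{u_b(X',Y)}\,dY .
\]
We use the following consequences of the WKB construction and Egorov's theorem on bounded intervals of $s$; see \cite{BGT,GS,Z}. They hold uniformly in $j$. The function $u_b$ and its derivatives are polynomially bounded in $h^{-1}$, and are $O(h^\infty)$ away from the points $X$ reached by trajectories in $\supp b$. The operator $U(s)\Op_h(b)U(s)^*$ is pseudodifferential, with principal symbol $b$ transported by the flow. Finally, $G_b$ is a semiclassical Lagrangian distribution, associated with the relation of lying on a common trajectory of $g_j(t_j)$.

We rescale a triple $F$ to
\begin{equation}\label{resc}
f(s,x)=(f_2,f_1,f_0)=(F_2,\,-2hF_1,\,h^2F_0)(t_j+hs/2,x),
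\end{equation}
and write $\beta_f=2hB'_F$. By \eqref{lin}, $\beta_f(u,v)$ is the integral in $dVds$ of $f$ against products of $u$, $\bar v$ and their first semiclassical derivatives. On solutions with momenta $\xi_1$ and $\xi_2$ its principal symbol is
\begin{equation}\label{S}
S(f)=f_2(\xi_1,\xi_2)+f_1\Big(\frac{\xi_1+\xi_2}2\Big)+f_0+\tfrac14|\xi_1-\xi_2|^2\tr f_2 .
\end{equation}
For given $b_1,b_2$ and compactly supported $f$ we define $\T f\in L^2(N\times N)$ by
\[
\T f(Y_1,Y_2)=(2\pi h)^{n/2}\beta_f\big(u_{b_1}(\cdot,Y_1),u_{b_2}(\cdot,Y_2)\big).
\]

For a compact interval $I$, let $\U(I)$ be the open set of trajectories which lie outside $\ol\Omega$ at both ends of $I$. Given $b_i\in C_0^\infty(\U(I_i))$, $i=1,2$, we choose smooth cut-offs $0\leq\tau_i\leq1$ supported in the interior of $I_i$. We take $\tau_i=1$ except so near the ends of $I_i$ that all trajectories in $\supp b_i$ are outside $\ol\Omega$ there. We put $\tau=\tau_1\tau_2$.

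\begin{lemma}\label{exact}
Let $F_j$ be smooth on $[0,t'_j]\times M$, where $t'_j\leq T$ and $(t'_j-t_j)/h_j\to\infty$. Let $f_j$ be the rescaling of $F_j^\circ$, and suppose that it is locally bounded in some Sobolev space. Then, for $b_i$ and $\tau$ as above,
\[
\sup_{Y_1,Y_2}\big|\beta_{\tau f_j}\big(u_{b_1}(\cdot,Y_1),u_{b_2}(\cdot,Y_2)\big)\big|\leq Ch^{-K}E_{F_j}(t'_j)+O(h^\infty),
\]
where $K$ depends only on $n$, and $C$ is independent of $j$.
\end{lemma}

\begin{proof}
Take $\psi'\in C_0^\infty(\Omega)$ equal to $1$ near $M''$. Then $\psi'P_{c_j}(\tau_iu_{b_i})=O(h^\infty)$ in $C^\infty$. Solve $P_{c_j}r_i=-\psi'P_{c_j}(\tau_iu_{b_i})$ on $[0,T]\times N$, with $r_1=0$ before $I_1$ and $r_2=0$ after $I_2$. The energy estimates on $N$ give $r_i=O(h^\infty)$ in $C^\infty$.

The functions $v_i=\tau_iu_{b_i}+r_i$ solve the equation near $M''$, and their $C^3$ norms in $(t,x)$ are $O(h^{-K/2})$. By \eqref{lininv} we have $\beta_{f_j}(v_1,v_2)=2hB'_{F_j}(v_1,v_2)$, which is at most $Ch^{-K}E_{F_j}(t'_j)$ in modulus. All products involved are supported in a bounded interval of $s$. So the terms containing $r_i$ or $\p_s\tau_i$ contribute $O(h^\infty)$.
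\end{proof}

We next define the defect measure. Fourier transforms $\hat f(\sigma,\xi)$ are taken in $(s,x)$, componentwise, using a fixed finite atlas and partition of unity on $N$. Put
\[
\Gamma=|\sigma|/\pair\xi+h|\xi| .
\]
A sequence $f_j$ supported in $\R\times M''$ is \emph{tame} if, for every $\chi\in C_0^\infty(\R)$, the sequence $\chi(s)f_j$ is bounded in some Sobolev space and $\pair\xi^{-1/2}\widehat{\chi f_j}$ is bounded in $L^2(\{\Gamma\leq R\})$ for each $R$. (It is enough that $f_j$ be defined on intervals exhausting $\R$.) We use the variables
\[
\vs=-\sigma/|\xi|\in\R,\qquad e=\xi/|\xi|\in S^*_xN,\qquad r=h|\xi|\in[0,\infty),
\]
and let $\mathcal S$ be the space of all $(X,\vs,e,r)$, \emph{including} $r=0$. A function $\mathfrak a\in C_0^\infty(\mathcal S)$, cut off for $|\xi|\leq1$, gives a family of symbols which is bounded in $S^0_{1,0}$ and supported in some set $\{\Gamma\leq R\}$. Let $Q_{\mathfrak a}$ be its classical quantization, with kernel supported near the diagonal.

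For the rest of this section, suppose that $f_j$ is tame and converges weakly to zero. Then $(Qf_j,f_j)\to0$ for every bounded family $Q$ of compactly supported operators which is smoothing, or which has order $-2$ and symbols supported in $\{\Gamma\leq R\}$. The construction of \cite{G,Ta}, by G\aa rding's inequality, therefore applies. Along a subsequence it gives a Radon measure $\nu$ on $\mathcal S$, with non-negative Hermitian values, such that
\[
(Q_{|\xi|^{-1}\mathfrak a}f_j,f_j)\longrightarrow\int\tr(\mathfrak a\,d\nu)
\]
for all matrix symbols $\mathfrak a$. Let $|\nu|$ be its trace. We write $d\nu=\sum_lf^l\otimes\ol{f^l}\,d|\nu|$ with $\sum_l|f^l|^2=1$, and abbreviate $|S|^2=\sum_l|S(f^l)|^2$.

A \emph{collision} is a point of $\mathcal S$ together with a covector $p\in T_x^*N$ such that $\pair{p,e}=\vs$. It determines two trajectories $\gamma_1,\gamma_2$, which pass through $x$ at time $s$ with momenta
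\[
\xi_1=p-re/2,\qquad\xi_2=p+re/2 .
\]
Note that $|\xi_2|^2-|\xi_1|^2=2r\vs$, and that $\gamma_1=\gamma_2$ if $r=0$. On the space of collisions we define the measure
\[
dm=|S|^2\,dp\,d|\nu|,
\]
where $dp$ is Lebesgue measure on the hyperplane $\pair{p,e}=\vs$.

\begin{lemma}\label{near}
There is $\ell_0>0$, depending only on $\K$, with the following property. Let $b_1,b_2$ be supported in $\{|\xi|<V\}$. Let $\chi\in C_0^\infty(\R)$ and $\mathfrak a\in C_0^\infty(\mathcal S)$ be real and supported in a common time interval of length $3\ell_0/V$. Then $\T Q_{\mathfrak a}f_j$ is bounded, and
\[
\norm{\T(\chi f_j)}^2\to2\pi\!\int\chi^2|b_1(\gamma_1)b_2(\gamma_2)|^2dm,\qquad
\big(\T(\chi f_j),\T Q_{\mathfrak a}f_j\big)\to2\pi\!\int\chi\mathfrak a\,|b_1(\gamma_1)b_2(\gamma_2)|^2dm .
\]
\end{lemma}

\begin{proof}
By homogeneity of the flow we may take $V=1$. We have
\[
(\T f,\T f')=\iint f(X)\,\mathcal N(X,X')\,\ol{f'(X')}\,dXdX',
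\]
where the entries of $\mathcal N$ are sums of terms $(2\pi h)^nG_{b_1}\ol{G_{b_2}}$, with semiclassical derivatives applied to the factors. Modulo $O(h^\infty)$, we may assume that $x,x'$ lie in a coordinate ball of radius $O(\ell_0)$. Each factor is then an oscillatory integral with phase $\varphi(X,\eta)-\varphi(X',\eta)$, where $\varphi$ solves the eikonal equation and equals $x\cdot\eta$ at one time. By Taylor's formula and a change of the variable $\eta$, it has the form
\[
(2\pi h)^{-n}\int e^{\frac ih[(x-x')\cdot\xi-(s-s')H(X,X',\xi)]}\,\mathfrak b(X,X',\xi)\,d\xi .
\]
Here $\mathfrak b$ is bounded in $C_0^\infty$, $H(X,X,\xi)=\frac12|\xi|^2_{g_j(t_j)}$, and $H$ is strictly convex in $\xi$ if $\ell_0$ is small.

In the product of two such integrals, substitute $\xi_1=p-h\zeta/2$ and $\xi_2=p+h\zeta/2$. The powers of $h$ cancel, and we obtain
\[
(2\pi)^{-n}\iint e^{-i(x-x')\cdot\zeta+i(s-s')\Theta}\,\mathfrak b_1\ol{\mathfrak b_2}\,dp\,d\zeta,\qquad
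\Theta=\frac{H(p+h\zeta/2)-H(p-h\zeta/2)}h .
\]
Bounded $\zeta$ contribute a bounded family of smooth kernels. For $|\zeta|\geq1$, the quotient $\Theta/|\zeta|$ is a smooth function of $X,X',p,\zeta/|\zeta|$ and $h|\zeta|\geq0$. By convexity, its derivative with respect to $p$ in the direction $\zeta/|\zeta|$ is bounded below. We can therefore use $\sigma=-\Theta$ as a variable of integration. This gives a classical pseudodifferential operator in $X$ with amplitude
\[
2\pi\int\delta(\sigma+\Theta)\,\mathfrak b_1\ol{\mathfrak b_2}\,dp .
\]
This amplitude is $|\zeta|^{-1}$ times a function of $(X,X',\sigma/|\zeta|,\zeta/|\zeta|,h|\zeta|)$ which is bounded in $C_0^\infty$. On the diagonal we have $\Theta=\pair{p,\zeta}$. By Egorov's theorem and \eqref{S}, the amplitude of $\mathcal N$ on the diagonal is therefore the quadratic form
\[
f\mapsto\frac{2\pi}{|\zeta|}\Big(\int_{\pair{p,e}=\vs}|S(f)|^2|b_1(\gamma_1)b_2(\gamma_2)|^2dp+o(1)\Big).
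\]
All the assertions now follow from the symbolic calculus and the definition of $\nu$.
\end{proof}

The next lemma shows that distant parts of one trajectory interact only at $\vs=0$.

\begin{lemma}\label{far}
Let the trajectory $\gamma$ pass through $X_0=(s_0,x_0)$, let $\vs_0>0$, and let $\chi\in C_0^\infty(\R)$ vanish near $s_0$. Suppose that $b_1=b_2=b$ is supported sufficiently near $\gamma$, that $\mathfrak a$ is supported in $\{|\vs|\geq\vs_0\}$, and that the kernel of $Q_{\mathfrak a}$ is supported sufficiently near $(X_0,X_0)$. Then $(\T Q_{\mathfrak a}f_j,\T(\chi f_j))\to0$.
\end{lemma}

\begin{proof}
It suffices to show that $\mathcal N$, after applying the transpose of $Q_{\mathfrak a}$ in $X$, is bounded in $C^\infty$ for $s'\in\supp\chi$. By compactness we may work with $X'$ near one point $X'_0=(s'_0,x'_0)$, where $s_0'\neq s_0$. If $X_0'$ is not on $\gamma$, then $G_b=O(h^\infty)$. Otherwise, modulo $O(h^\infty)$, the function $G_b$ and its semiclassical derivatives have the form
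\[
h^{-(n+n')/2}\int_{\R^{n'}}e^{i\varphi(X,X',\eta)/h}\,\mathfrak b\,d\eta .
\]
Here $\varphi$ is a non-degenerate phase which converges in $C^\infty$ as $j\to\infty$. The amplitude is supported near the critical point $\eta_0$ corresponding to $\gamma$. So the entries of $\mathcal N$ are integrals $\iint e^{i\Psi}\mathfrak b'\,d\eta\,d\zeta$, with bounded amplitudes and
\[
\Psi=h^{-1}\big(\varphi(\eta-h\zeta/2)-\varphi(\eta+h\zeta/2)\big).
\]
All derivatives of $\Psi$ in $(X,X',\eta)$ are $O(|\zeta|)$. Up to an arbitrarily small multiple of $|\zeta|$, we have $\p_\eta\Psi=-\varphi''_{\eta\eta}\zeta$ and $\p_X\Psi=-\varphi''_{X\eta}\zeta$. The Hessians here are those of the limit phase at $(X_0,X'_0,\eta_0)$.

Outside a conic neighbourhood of $\ker\varphi''_{\eta\eta}$, integration by parts in $\eta$ gives rapid decay in $\zeta$. A non-zero $\zeta\in\ker\varphi''_{\eta\eta}$ defines a non-zero tangent vector to the Lagrangian along which $X$ and $X'$ are fixed. This is a non-zero Jacobi field $\mathcal Y$ along $\gamma$ which vanishes at $s_0$ and $s_0'$. Since $\pair{\mathcal Y,\dot x}$ is affine in $s$, it vanishes identically, and so does the variation $\pair{\nabla_s\mathcal Y,\dot x}$ of the energy. Hence $\varphi''_{X\eta}\zeta=(0,\nabla_s\mathcal Y(s_0))\neq0$. For $\zeta$ near the kernel, $\p_X\Psi$ thus has size comparable to $|\zeta|$ and lies in the cone $|\sigma|<\frac12\vs_0|\xi|$. Applying the transpose of $Q_{\mathfrak a}$ then gives rapid decay in $\zeta$, by non-stationary phase.
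\end{proof}

\section{Sequences with Vanishing Data}\label{s4}

Fix $\chi_*\in C_0^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$. For an integer $k\geq1$, and for $s_0\in\R$ and $\rho>0$, put
\[
[f]_{s_0,\rho}=\norm{\pair\xi^{-1/2}(1+\rho\Gamma)^{-k-4}\Big(\chi_*\Big(\frac{s-s_0}\rho\Big)f\Big)^{\wedge}}_{L^2}.
\]

\begin{proposition}\label{compact}
There is $k_0\geq1$, depending only on $\K$, such that the following holds for $k\geq k_0$. Let $f_j$ be supported in $\R\times M''$, and assume:
\begin{enumerate}
\item[(i)] $\Pi_i(t_j+hs/2)f_{j,i}=0$ for $i=1,2$;
\item[(ii)] the supremum in Lemma \ref{exact} tends to $0$ for all $I_i$, $b_i$ and $\tau_i$;
\item[(iii)] for some $a\geq0$ and $C$, we have $\limsup_j[f_j]_{s_0,1}\leq Ce^{as_0/2}$ for all $s_0$;
\item[(iv)] if $a=0$, then $\limsup_j[f_j]_{s_0,\rho}\leq C\rho^{1/2-k}$ for all $s_0$ and all $\rho\geq1$.
\end{enumerate}
Then, along a subsequence, the norm of $\pair\xi^{-1/2}\widehat{\chi_*f_j}$ in $L^2(\{\Gamma\leq R\})$ tends to $0$ for every $R$.
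\end{proposition}

We assume (i)--(iv) throughout this section. By (iii) the sequence is tame, and we may suppose that it has a weak limit $f$.

\begin{lemma}\label{weak}
The weak limit $f$ is zero.
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{poly}
\text{if }\psi\in C_0^\infty(\R\times N)\text{ and }s_0\mapsto\pair{f(s_0+\cdot),\psi}\text{ is a polynomial, then it is zero.}
\end{equation}
By (iii) this function is $O(e^{as_0/2})$, which proves the claim if $a>0$. If $a=0$ it is constant. Average it against a smooth probability density of width $\rho/4$, with $\rho$ large. By (iv) the constant is $O(\rho^{-k})$, so it vanishes.

In (ii), take $I_1=I_2$ and $Y_1=Y_2=Y$, integrate in $Y$, and multiply by $h^n$. Egorov's theorem gives, in the limit,
\[
\iint\tau(s)\big(f_2(\xi,\xi)+f_1(\xi)+f_0\big)(s,\gamma(s))\,b_1(\gamma)\ol{b_2(\gamma)}\,ds\,d\gamma=0 .
\]
Regard $f_2,f_1,f_0$ as distributions on $\R\times S^*N$, and restrict them to a flow box. They have compact support in $y$. We apply the last identity to the trajectories which cross the box with speed $1/\lambda$, and obtain
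\[
\int(f_2+\lambda f_1+\lambda^2f_0)(s+\lambda y,y,z)\,dy=0\qquad(\lambda>0)
\]
in the sense of distributions. Under this integral $\lambda\p_s$ may be replaced by $-\p_y$. Applying $\p_s^2$, we find
\[
\int W(s+\lambda y,y,z)\,dy=0,\qquad W=\p_s^2f_2-\p_s\p_yf_1+\p_y^2f_0 .
\]
After convolving in $s$ and testing in $z$, the left side is smooth in $\lambda\in\R$. Its $i$-th derivative at $\lambda=0$ gives $\p_s^i\int y^iW\,dy=0$. By \eqref{poly}, all the moments $\int y^iW\,dy$ vanish. Hence $W=0$.

As the box was arbitrary, $2\p_s^2f_2=d_2w$, where $w^\flat=\p_sf_1-df_0$. By (i), $\Pi_2f_2=0$ and $\Pi_1f_1=0$ for the limit metric. Applying $\Pi_2$ gives $w=0$, and then applying $\Pi_1$ gives $f_0=0$. Thus $\p_sf_1=0$ and $\p_s^2f_2=0$, and \eqref{poly} shows that $f=0$.
\end{proof}

The measures $\nu$ and $m$ are now defined. By (i) and Lemma \ref{left}(2), $d_i^*f_{j,i}$ is the image of $f_{j,i}$ under an operator which is smoothing in $x$. Such an operator is microlocally smoothing in $X$ where $|\sigma|\leq R|\xi|$. It follows that $f_2^l(e,\cdot)=0$ and $f_1^l(e)=0$ almost everywhere. For triples with this property,
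\begin{equation}\label{Sp}
S(f)=f_2(p,p)+f_1(p)+f_0+\tfrac14r^2\tr f_2 .
\end{equation}
This polynomial depends only on the component of $p$ orthogonal to $e$. It vanishes on an open subset of the hyperplane $\pair{p,e}=\vs$ only if $f=0$.

For a set $J$ of times, let $m_J$ be the image of $m|_{s\in J}$ under the map which sends a collision to its pair $(\gamma_1,\gamma_2)$. The next lemma says that the contribution of one collision must be cancelled by other collisions of the same pair.

\begin{lemma}\label{coll}
Let $I=I_1\cap I_2$, and let $J\subset I$ be a closed interval of length at most $\ell_0/V$. On the set of pairs in $\U(I_1)\times\U(I_2)$ with speeds less than $V$, we have
\begin{equation}\label{ci}
m_J\leq C(1+V|I|)\,m_{I\setminus J},
\end{equation}
where $C$ depends only on $\K$.
\end{lemma}

\begin{proof}
Take a partition of unity $\chi_0,\dots,\chi_{i_0}$ on $I$, with $i_0\leq C(1+V|I|)$ and $\chi_0=1$ on $J$, whose members are supported in intervals of length $3\ell_0/V$. By (ii), $\T(\tau f_j)\to0$. Hence
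\[
\norm{\T(\chi_0\tau f_j)}^2\leq i_0\sum_{i\geq1}\norm{\T(\chi_i\tau f_j)}^2+o(1).
\]
We have $\tau=1$ at all collisions in $I\times\ol\Omega$ of pairs in $\supp b_1\times\supp b_2$. Lemma \ref{near} therefore gives $\int|b_1b_2|^2dm_J\leq i_0\int|b_1b_2|^2dm_{I\setminus J}$. Sums of products $|b_1(\gamma_1)|^2|b_2(\gamma_2)|^2$ approximate every non-negative continuous function with compact support in the set under consideration. This proves \eqref{ci}.
\end{proof}

\begin{lemma}\label{energy}
The measure $\nu$ is supported in $\{\vs=0\}$.
\end{lemma}

\begin{proof}
Fix $(s_0,x,\vs,e,r)$ with $x\in M''$ and $\vs\neq0$. By the remark after \eqref{Sp}, it suffices to show that $m$ vanishes near one collision over this point.

Suppose that $r=0$. Take $p=\vs e$, let $\gamma$ be the corresponding trajectory, and let $I_1=I_2$ be the time interval of its passage. Let $\chi$ have small support and equal $1$ near $s_0$. Take $b$ and $\mathfrak a\geq0$ as in Lemma \ref{far}, applied to the cut-off $(1-\chi)\tau$. Since $\T(\tau f_j)\to0$, Lemmas \ref{near} and \ref{far} give $\int\mathfrak a\,|b(\gamma_1)b(\gamma_2)|^2dm=0$, as required.

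For $r>0$ we use the following fact, valid for nearby $v_1,v_2$ in a bounded subset of $T_xN$:
\begin{equation}\label{cubic}
\exp_xv_1=\exp_xv_2\quad\Longrightarrow\quad\big||v_1|^2-|v_2|^2\big|\leq C|v_1-v_2|^3 .
\end{equation}
To prove it, let $v(\lambda)$, $0\leq\lambda\leq1$, be the segment from $v_1$ to $v_2$. Let $(x(\lambda),\eta(\lambda))$ be the position and momentum, at time one, of the geodesic with initial velocity $v(\lambda)$. In a chart we have $\int x'\,d\lambda=0$ and $|x''|\leq C|v_1-v_2|^2$, so that $|x'|\leq C|v_1-v_2|^2$. By the Gauss lemma,
\[
\tfrac12(|v_2|^2-|v_1|^2)=\int_0^1\eta\cdot x'\,d\lambda=\int_0^1(\eta-\eta(0))\cdot x'\,d\lambda,
\]
and \eqref{cubic} follows.

Now take $p=\vs e+P\theta$, where $\theta\perp e$ is a unit covector and $P$ is large. Both trajectories follow closely the passage through $(x,\theta)$. They lie in $\U(I)$ for an interval $I$ about $s_0$ of length at most $\ell/P$. If they met again at a time $s_0+s\in I$, then \eqref{cubic} would give $2r|\vs|s^2\leq Cr^3|s|^3$. This is impossible for $0<|s|\leq\ell/P$ when $P$ is large. So, for a small neighbourhood $J$ of $s_0$, the right side of \eqref{ci} vanishes near this pair.
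\end{proof}

From now on $p\perp e$, and the two trajectories of a collision have the same speed $(|p|^2+r^2/4)^{1/2}$. We first use slow particles, for which the growth in (iii) acts as a strong attenuation.

\begin{lemma}\label{atten}
If $a>0$, there are $C,\kappa_0>0$ such that, for all $s_0$ and all small $R$,
\[
|\nu|\big(\{|s-s_0|\leq1,\ r\leq R\}\big)\leq Ce^{as_0}e^{-\kappa_0/R^2}.
\]
\end{lemma}

\begin{proof}
Write $p=|p|\theta$, so that \eqref{Sp} reads $S=S_0+|p|S_1+|p|^2S_2$, with $S_i$ independent of $|p|$. On the set of $(s,x,e,r,\theta)$ define $d\bar m=\sum_i|S_i|^2d\theta\,d|\nu|$. Here $d\theta$ is the measure on the unit sphere of $e^\perp$, which consists of two points if $n=2$. For $r\leq1$, the projection of $\bar m$ to $\mathcal S$ is comparable to $|\nu|$.

Fix a flow box, and extend $y,z$ to be homogeneous of degree zero. For $(x,\theta)$ in the box put
\[
\zeta=r\frac d{d\lambda}z(x,\theta+\lambda e)\Big|_{\lambda=0},\qquad D=\max\big(|z(x,\theta)|,\ |\zeta|/R\big).
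\]
A non-zero vertical vector is not parallel to $\p_y$, so $|\zeta|$ is comparable to $r$. For $1\leq D_0\leq2$ let
\[
\mu(y_0,D_0)=\sup_{s_0}e^{-as_0}\,\bar m\big(\{|s-s_0|\leq1,\ y\geq y_0,\ D\leq D_0\}\big).
\]
By (iii) this is bounded, uniformly for small $R$. It vanishes for $y_0\geq L-\eps$, and it is independent of $y_0$ for $y_0\leq\eps$. Since finitely many boxes cover $S^*\ol\Omega$, it suffices to show that $\mu(0,1)\leq Ce^{-\kappa_0/R^2}$.

\emph{Step 1: $D$ is almost conserved.} Fix a small $d>0$, depending only on the box and on $\ell_0$. Let $0<v\leq d$, and let $R$ be small depending on $v$. For $\eps\leq y_0\leq L-\eps$, consider the set $\mathcal A$ of collisions with
\[
|s-s_0|\leq1,\qquad y_0-d\leq y\leq y_0,\qquad D\leq D_0,\qquad v\leq|p|\leq(1+d)v .
\]
Their trajectories stay in the box during $I=[s_0-y_0/v,\ s_0+(L-y_0)/v]$, and they belong to $\U(I)$. Since the flow is Lipschitz, every collision of such a pair during $I$ has $r=O(R)$. The values $z_1,z_2$ of $z$ on the two trajectories are constant in time, and so is the speed $|\xi_1|$. At each collision $z_1$ and $z_2$ are the values $z(x,\theta\mp re/(2|p|))$. Taylor's formula gives
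\[
\tfrac12(z_1+z_2)=z(x,\theta)+O_v(R^2),\qquad|\xi_1|(z_2-z_1)=\zeta+O_v(R^3).
\]
Hence every collision of such a pair during $I$ has $D\leq D_0':=D_0+C_vR^2$.

\emph{Step 2: one layer.} Assume $D_0'\leq2$. Apply \eqref{ci} to the pairs arising from $\mathcal A$, with $I_1=I_2=I$, $V=2v$ and $J=[s_0-3d/v,\ s_0+3d/v]$. The constant in \eqref{ci} is independent of $v$. We have $\int_v^{(1+d)v}|S|^2|p|^{n-2}d|p|\geq C^{-1}v^{n+3}\sum_i|S_i|^2$, so the left side of \eqref{ci} is at least
\[
C^{-1}v^{n+3}\,\bar m\big(\{|s-s_0|\leq1,\ y_0-d\leq y\leq y_0,\ D\leq D_0\}\big).
\]
The collisions after $J$ have $y\geq y_0$, so their mass is at most $C_ve^{as_0}\mu(y_0,D_0')$. Summing a geometric series, we see that the collisions before $J$ have mass at most $Ce^{as_0-3ad/v}\mu(0,D'_0)$. Therefore
\[
\mu(y_0-d,D_0)\leq C_v\,\mu(y_0,D_0')+Cv^{-n-3}e^{-3ad/v}\mu(0,D_0').
\]
The last coefficient tends to zero as $v\to0$.

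\emph{Step 3: iteration.} We claim that for $y_0=L-\eps,\ L-\eps-d,\dots$ and every $\eta>0$ there is $C_\eta$ such that
\[
\mu(y_0,D_0)\leq\eta\,\mu(0,D_0+C_\eta R^2)\quad\text{whenever }R\leq C_\eta^{-1}\text{ and }D_0+C_\eta R^2\leq2 .
\]
This is trivial for the first value of $y_0$. To pass from $y_0$ to $y_0-d$, choose $v$ so that the last coefficient in Step 2 is at most $\eta/2$, and use the claim at $y_0$ with $\eta/(2C_v)$. After finitely many steps we reach $y_0\leq\eps$, and obtain
\[
\mu(0,D_0)\leq\tfrac12\mu(0,D_0+CR^2)
\]
with $C$ independent of $R$. Starting from $D_0=1$, we apply this inequality $\lfloor1/(CR^2)\rfloor$ times.
\end{proof}

We now use backscattering. Let $|\nu|_R=R^4\nu_2+R^2\nu_1+\nu_0$, where $\nu_i$ is the trace of the diagonal block of $\nu$ belonging to $f_i$. Put
\[
\mathfrak n(R)=\sup_{s_0}e^{-as_0}|\nu|_R\big(\{|s-s_0|\leq1/R,\ r\leq R\}\big),
\]
which is finite by (iii).

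\begin{lemma}\label{back}
There are $C_0>1$ and $\vartheta\in(0,1)$, depending only on $\K$, such that
\[
\mathfrak n(R)\leq C_0e^{aC_0/R}\,\mathfrak n(\vartheta R)\qquad\text{for all }R>0 .
\]
\end{lemma}

\begin{proof}
Let $(x_0,e_0)\in S^*M''$. Let $\gamma:[-L_-,L_+]\to\ol{\Omega'}$ be the passage with $\gamma(0)=x_0$ and $\dot\gamma(0)=e_0$. For small $\eta>0$, consider the set $\mathcal A$ of collisions with $(x,e)$ within distance $\eta$ of $(x_0,e_0)$ and
\[
|s-s_0|\leq\eta/R,\qquad(1-\eta)R\leq r\leq R,\qquad|p|\leq\eta R .
\]
Put $y=R(s-s_0)/2$. The positions of $\gamma_2$ and $\gamma_1$ are close to $\gamma(y)$ and $\gamma(-y)$ respectively. Let $I_2$ be given by $y\in[-L_-,L_+]$, and $I_1$ by $y\in[-L_+,L_-]$. Then $\gamma_i\in\U(I_i)$ if $\eta$ is small. Let $J$ be the part of $I=I_1\cap I_2$ where $|y|\leq\ell_0/4$.

We claim that, if $\eta$ is small depending only on $\K$, every collision of these pairs during $I\setminus J$ has $r\leq(1-\eta)R$. By scaling we may take $R=1$. If the claim fails, let $\eta\to0$. For some metric of our compact family we obtain a passage, and a value $y\neq0$, with
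\[
\gamma(y)=\gamma(-y),\qquad\tfrac12|\dot\gamma(y)+\dot\gamma(-y)|\geq1 .
\]
Then $\dot\gamma(y)=\dot\gamma(-y)$, so $\ol{\Omega'}$ contains a closed geodesic. This is a contradiction.

Fix such an $\eta$, put $\vartheta=1-\eta$, and apply \eqref{ci} with $V=R$. For $r\leq R$, the integrals of $|S(f)|^2$ over $\{|p|\leq\eta R\}$ and over $\{|p|\leq R\}$ are both comparable to $R^{n-1}(R^4|f_2|^2+R^2|f_1|^2+|f_0|^2)$, by \eqref{Sp}. Hence the $|\nu|_R$-measure of the projection of $\mathcal A$ to $\mathcal S$ is at most
\[
C\,|\nu|_R\big(\{|s-s_0|\leq2\ell/R,\ r\leq\vartheta R\}\big),
\]
where $C$ depends only on $\K$. A bounded number of these projections cover the part of $\supp\nu$ with $\vartheta R\leq r\leq R$ in any time interval of length $2/R$. Since $|\nu|_R\leq\vartheta^{-4}|\nu|_{\vartheta R}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
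Choose $k_0$ with $C_0\vartheta^{2k_0-1}<1$. Fix $R$ and put $R_i=\vartheta^iR$. Iterating Lemma \ref{back} gives
\[
\mathfrak n(R)\leq C_0^i\,e^{aC/R_i}\,\mathfrak n(R_i).
\]
If $a>0$, Lemma \ref{atten} gives $\mathfrak n(R_i)\leq Ce^{a/R_i-\kappa_0/R_i^2}$ for large $i$. If $a=0$, condition (iv) with $\rho=2/R_i$ gives $\mathfrak n(R_i)\leq CR_i^{2k-1}$. In both cases we let $i\to\infty$ and obtain $\mathfrak n(R)=0$. Thus $\nu=0$. This proves the required convergence on $\{\Gamma\leq R,\ |\xi|\geq R_0\}$ for a fixed large $R_0$. The rest of $\{\Gamma\leq R\}$ is a bounded set, on which the convergence follows from Lemma \ref{weak}.
\end{proof}

\section{Stable Determination of the Linearized Coefficients}\label{s5}

Flat triples are extended by zero to $t<0$.

\begin{proposition}\label{linear}
There are integers $\kappa,m_0$ and a constant $C$, depending only on $\K$, with the following property. If $c\in\K$, $0<T_1\leq T$, and $F$ is smooth and flat on $[0,T_1]\times M$, then
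\[
|\pair{F^\circ,\psi}|\leq C\norm\psi_{C^{m_0}}\sup_{0<t\leq T_1}t^{-2\kappa}E_F(t)\qquad\text{for all }\psi\in C_0^\infty((-\infty,T_1)\times N).
\]
\end{proposition}

\begin{proof}
Fix $k\geq\max(k_0,K)$, where $K$ is as in Lemma \ref{exact}. For $\kappa\geq K+2$ and $0<t<T_1$ put
\[
\omega(t)=\Big(\frac{T_1-t}t\Big)^\kappa,\qquad\delta(t)=\frac{t(T_1-t)}{\kappa T_1}.
\]
Then
\begin{equation}\label{weight}
(\log\omega)'=-1/\delta,\qquad|\delta'|\leq1/\kappa,\qquad\delta(t)\leq\min(t,T_1-t)/\kappa .
\end{equation}
For $0<h\leq\delta(t)$ let $\mathsf N(t,h)=[f]_{0,1}$, where $f$ is the rescaling \eqref{resc} of $F^\circ$ about $t$ with parameter $h$. Put
\[
\mathsf Q=\sup_{t,h}\ \omega(t)\,\big(h/\delta(t)\big)^k\,\mathsf N(t,h).
\]
This is finite because $F^\circ$ is flat. We claim that for some $\kappa$, and for all $c$, $T_1$ and $F$,
\begin{equation}\label{claim}
\mathsf Q\leq\kappa\,\sup_t\ \omega(t)\,\delta(t)^{-K}E_F(\min(2t,T_1)).
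\end{equation}

Suppose not. For each large $\kappa=j$ take a counterexample $c_j$, $T_{1,j}$, $F_j$. Choose $(t_j,h_j)$ at which at least half of the supremum $\mathsf Q$ is attained, and normalize $F_j$ so that $\mathsf N(t_j,h_j)=1$. By \eqref{weight}, a subsequence satisfies the assumptions of Section \ref{s3}, and has $h_j/\delta(t_j)\to a\in[0,1]$. Let $f_j$ be the rescaling of $F_j^\circ$ about $t_j$. We check the hypotheses of Proposition \ref{compact}.

Condition (i) holds by construction. Put $t_j'=\min(2t_j,T_{1,j})$. The failure of \eqref{claim} gives
\[
h_j^{-K}E_{F_j}(t'_j)\leq\frac2j\Big(\frac{h_j}{\delta(t_j)}\Big)^{k-K}\leq\frac2j .
\]
Thus (ii) will follow from Lemma \ref{exact} once (iii) is known.

Let $t=t_j+h_js_0/2$. By \eqref{weight}, $\delta(t)/\delta(t_j)\to1$ and $\omega(t_j)/\omega(t)\to e^{as_0/2}$, locally uniformly in $s_0$. Writing $f^{(\rho)}=(f_2,\rho f_1,\rho^2f_0)$, we deduce from the choice of $(t_j,h_j)$ that
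\begin{equation}\label{scales}
\rho^{-1/2}\big[f_j^{(\rho)}\big]_{s_0,\rho}=\mathsf N(t,\rho h_j)\leq3e^{as_0/2}\rho^{-k}
\end{equation}
whenever $\rho h_j\leq\delta(t)$, for $s_0$ in a bounded set and $j$ large. If $a=0$, every fixed $\rho\geq1$ is eventually allowed, and this gives (iv).

In all cases every $\rho\leq\frac12$ is allowed. Multiplication by cut-offs in $s$ of width at least $\rho$ is uniformly bounded for the Fourier weight in $[\,\cdot\,]_{s_0,\rho}$, because
\[
1+\rho\Gamma(\sigma+\sigma',\xi)\leq(1+\rho\Gamma(\sigma,\xi))(1+\rho|\sigma'|).
\]
Splitting $\chi_*(s-s_0)$ into $O(1/\rho)$ pieces and using \eqref{scales}, we obtain
\begin{equation}\label{tail}
\norm{\pair\xi^{-1/2}(1+\rho\Gamma)^{-k-4}\big(\chi_*(s-s_0)f_j\big)^\wedge}_{L^2}\leq Ce^{as_0/2}\rho^{-k-3},\qquad0<\rho\leq\tfrac12,
\end{equation}
for large $j$, uniformly in $\rho$. The case $\rho=\frac12$ gives (iii).

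Now use \eqref{tail} with $s_0=0$ and $\rho=1/R$. The region $R\leq\Gamma\leq2R$ contributes at most $C/R$ to $[f_j]_{0,1}$. Summing over dyadic values, the same is true of the region $\Gamma\geq R$. By Proposition \ref{compact}, the contribution of $\Gamma\leq R$ tends to zero. This contradicts $[f_j]_{0,1}=1$, and \eqref{claim} is proved.

Fix this $\kappa$, and let $E_*=\sup t^{-2\kappa}E_F(t)$. Since $\omega\delta^{-K}\leq Ct^{-2\kappa}$, the estimate \eqref{claim} gives $\mathsf N(t,\delta(t))\leq CE_*/\omega(t)$. As $\delta$ varies slowly, there is a partition of unity $\chi_i$ on $(0,T_1)$ with bounded overlap, such that $\chi_i$ is supported in $|t-t_i|\leq\delta(t_i)/4$ and is smooth on that scale. Undoing the rescaling, we get
\[
|\pair{F^\circ,\chi_i\psi}|\leq CE_*\,\delta(t_i)^{-1}\omega(t_i)^{-1}\norm\psi_{C^{k+5}(\supp\chi_i\times N)} .
\]
With $m_0=k+\kappa+7$, the last norm is at most $C(T_1-t_i)^{\kappa+2}\norm\psi_{C^{m_0}}$. We conclude by summing over $i$, because
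\[
\int_0^{T_1}\delta^{-2}\omega^{-1}(T_1-t)^{\kappa+2}dt=\kappa^2T_1^2\int_0^{T_1}t^{\kappa-2}dt\leq C .\qedhere
\]
\end{proof}

\begin{lemma}\label{sol}
Let $c\in\K$ and $0<T_1\leq T$. Let $F$ be flat on $[0,T_1]\times M$, with given bounds on all its derivatives, and suppose that $\dv F_2=0$ and $\dv F_1=0$ in $M$. Then for all $l\geq0$ and $\alpha\in(0,1)$,
\[
\norm F_{C^l([0,T_1]\times M)}\leq CE_F(T_1)^\alpha,
\]
where $C$ depends only on $\K$, $l$, $\alpha$ and the given bounds.
\end{lemma}

\begin{proof}
Let $M^c$ be the closure of $N\setminus M$. We say that a tensor is \emph{bounded} if its restrictions to $[-1,T_1]\times M$ and to $[-1,T_1]\times M^c$ are smooth, with uniform bounds on all derivatives. We say that it is \emph{small} if these restrictions satisfy the asserted estimate for all $l$ and $\alpha$. By interpolation, a bounded tensor is small as soon as it is $O(E_F(T_1)^\alpha)$, for every $\alpha<1$, in one Sobolev norm of any order.

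The fields $w$ and $\phi$ in \eqref{red} are bounded, and hence so is $F^\circ$. Indeed, by Lemma \ref{left}(2), each differs by a smooth term from the $H^1$ solution of an equation $(d_i^*d_i+\psi)w'=d_i^*F'$ with $F'$ bounded. Derivatives of $w'$ tangential to $\p M$ are estimated by difference quotients. The equation then gives the normal derivatives on each side.

By flatness, $E_F(t)\leq\min(C_it^i,E_F(T_1))$ for every $i$. So $\sup t^{-2\kappa}E_F(t)\leq C_\alpha E_F(T_1)^\alpha$, and Proposition \ref{linear} shows that $F^\circ$ is small.

On $M^c$ we have $d_2w=-F_2^\circ$, and $w=0$ outside $\Omega$. At each time, Korn's inequality gives $\norm w_{H^1(M^c)}\leq C\norm{F_2^\circ}_{L^2(N)}$. Hence there is $\tilde w\in H^1(M)$ with the same trace as $w$ and the same bound. On $M$,
\[
F_2=F_2^\circ+d_2\tilde w+d_2(w-\tilde w).
\]
The last term is orthogonal to $F_2$, since $\dv F_2=0$. Thus $\norm{F_2}_{L^2(M)}\leq C\norm{F_2^\circ}_{L^2(N)}$, and $F_2$ and $w=\Pi_2F_2$ are small. It follows that $F_1-d\phi$ is small. The same argument, with Poincar\'e's inequality, shows that $F_1$ and $\phi$ are small. Then $F_0$ is small as well, by \eqref{red}.
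\end{proof}

\section{Stable Recovery of the Metric and the Potentials}\label{s6}

We first compare the D-to-N map with its linearization. After conjugation by the square root of the volume density, the spatial parts of $P_c$ form a smooth family of self-adjoint operators with the common domain $H^2(M)\cap H^1_0(M)$. Kato's theory \cite{Ka} therefore gives the well-posedness of \eqref{ibvp}. It also gives the estimate
\begin{equation}\label{kato}
\norm{u}_{H^1((0,T_1)\times M)}\leq C\norm{P_cu}_{H^1(0,T_1;L^2(M))}
\end{equation}
for $u$ vanishing on $\p M$ and near $t=0$.

\begin{lemma}\label{quad}
Let $c_1\in\K$, and let $G$ be a gauge transformation on $[0,T_1]\times M$. Suppose that $\tilde c=G^*c_2$ has given bounds on all its derivatives and a given lower bound on its metric. Put $F=\tilde c-c_1$. Then, with $E_F$ defined by $c_1$,
\[
E_F(T_1)\leq C\big(\norm{\Lambda_{c_1}-\Lambda_{c_2}}+\norm F^2_{C^2([0,T_1]\times M)}\big).
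\]
\end{lemma}

\begin{proof}
Let $u,v$ be as in the definition of $E_F(T_1)$. Let $\tilde u$ solve \eqref{ibvp} for $\tilde c$, with the boundary values of $u$. Since $P_{\tilde c}(\tilde u-u)=(P_{c_1}-P_{\tilde c})u$, the estimate \eqref{kato} gives $\norm{\tilde u-u}_{H^1}\leq C\norm F_{C^2}$. As $P_{c_1}v=0$, we have $B_{c_1}(\tilde u-u,v)=0$. By \eqref{green} and gauge invariance,
\[
(B_{\tilde c}-B_{c_1})(\tilde u,v)=\int_0^{T_1}\!\!\int_{\p M}\bar v\,(\Lambda_{c_1}-\Lambda_{c_2})(u|_{\p M})\,dt .
\]
By Taylor's formula, the left side equals $B'_F(u,v)+O(\norm F_{C^2}^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose first that $t_*=0$. We may assume that $l\geq3$ and $\alpha>\frac12$. We may also assume that $\mathsf d=\norm{\Lambda_{c_1}-\Lambda_{c_2}}$ is small, since otherwise the identity serves as $G$.

Following \cite{CDS}, we look for diffeomorphisms $\Phi_t$ fixing $\p M$, with $\Phi_0=\mathrm{id}$, such that $\tilde g=\Phi^*g_2$ satisfies
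\begin{equation}\label{slice}
\dv_{g_1(t)}\tilde g(t)=0,\qquad\norm{\tilde g(t)-g_1(t)}_{C^3(M)}\leq\eps_0 .
\end{equation}
The equation in \eqref{slice} is a quasilinear second order system for $\Phi_t$. Replacing $\Phi_t$ by $\Phi_t\circ\exp w$, where $w|_{\p M}=0$, we find that its linearization is $w\mapsto\dv_{g_1}\mathcal L_w\tilde g$. For $\tilde g=g_1$ this is a strongly elliptic Dirichlet problem with trivial kernel, and so an isomorphism from $C^{2,1/2}\cap H^1_0$ onto $C^{0,1/2}$. We fix $\eps_0$, depending only on $\K$, so that this remains true uniformly under \eqref{slice}. By the implicit function theorem, a smooth solution starts from $\Phi_0$ and continues uniquely as long as the inequality in \eqref{slice} is strict.

This solution obeys bounds which depend only on $\K$ and $\mathcal B$. Indeed, $\Phi_t$ is an isometry from $\tilde g(t)$ to $g_2(t)$, so the transformation law for Christoffel symbols bounds it in $C^4$. Schauder estimates for \eqref{slice} then bound all its spatial derivatives. Differentiation in $t$ gives
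\[
\dv_{g_1}\mathcal L_Z\tilde g=-\dv_{g_1}\Phi^*(\p_tg_2)-(\p_t\dv_{g_1})\tilde g,\qquad Z|_{\p M}=0,
\]
and by induction this bounds all time derivatives. Hence $\Phi$ exists on a maximal closed interval $[0,T_0]$. If $T_0<T$, equality holds in the second part of \eqref{slice} at $T_0$. The differentiated equations also determine the Taylor series of $\Phi$ at $t=0$ from those of $g_1$ and $g_2$. By \eqref{match}, it is the Taylor series of the identity.

Let $\phi(t)$ solve
\[
\Delta_{g_1}\phi=-\dv_{g_1}\big(\Phi^*A_2-\tfrac12Z^\flat-A_1\big),\qquad\phi|_{\p M}=0 .
\]
Put $G=(\Phi,\phi)$ and $F=G^*c_2-c_1$. Then $F$ is flat, its derivatives are uniformly bounded, and $\dv F_2=0$, $\dv F_1=0$. The function $\mu(T_1)=\norm F_{C^l([0,T_1]\times M)}$ is continuous on $[0,T_0]$ and vanishes at $0$. By Lemmas \ref{sol} and \ref{quad},
\[
\mu(T_1)\leq C\,\mathsf d^\alpha+C\mu(T_1)^{2\alpha},
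\]
with $C$ independent of $T_1$. Choose $\mu_0\in(0,\eps_0)$ with $C\mu_0^{2\alpha-1}\leq\frac12$, and suppose that $2C\mathsf d^\alpha<\mu_0$. Whenever $\mu(T_1)\leq\mu_0$, we have $\mu(T_1)\leq2C\mathsf d^\alpha$. By continuity, this bound holds on all of $[0,T_0]$. In particular the inequality in \eqref{slice} is strict at $T_0$, so $T_0=T$. This proves the theorem for $t_*=0$.

For general $t_*$, we apply this result on $[t_*,T]$, using inputs which vanish before $t_*$. On $[0,t_*]$ we reverse time. The map $v\mapsto\bar v(t_*-t)$ takes solutions for $c$ to solutions for $(g,-A,q)(t_*-t)$. By \eqref{green} and the symmetry of $B_c$, this replaces the D-to-N map by its transpose. On both intervals the difference of the D-to-N maps therefore has norm at most $C\mathsf d$. The two gauge transformations so obtained agree with the identity to infinite order at $t_*$, and hence they join smoothly.
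\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
If $g_1=g_2$, the solution of \eqref{slice} is $\Phi_t=\mathrm{id}$. If also $\dv A_1=\dv A_2$, then $\phi=0$.
\end{proof}

\section{Unique Determination of the System Modulo Gauge Invariance}\label{s7}

\begin{proof}[Proof of Theorem \ref{T1}]
Under \eqref{match}, the result is Theorem \ref{T2} with $\K=\{c_1\}$ and $\mathcal B=\{c_2\}$.

Suppose instead that both systems are stationary on an interval, which we translate to $(0,2t_0)$. We reduce to a known result for the wave equation, in the spirit of \cite{KKLM}. Let $H_j$ be the Dirichlet realization of the stationary operator $\Delta_{g_j,A_j}+q_j$. Let $u_j^f$ be the solution of the stationary system with boundary value $f\in C_0^\infty((0,t_0)\times\p M)$.

The states $u_j^f(t_0)$ are dense in $L^2(M)$. Indeed, if $\psi$ is orthogonal to all of them, then $e^{i(t-t_0)H_j}\psi$ has zero Cauchy data on $(0,t_0)\times\p M$. Its extension by zero solves the equation on a larger manifold. For a Schr\"odinger equation with smooth stationary coefficients on a connected manifold, an $L^2$ solution which vanishes on a non-empty open set throughout a time interval vanishes everywhere during that interval; see \cite[Theorem 1.5]{FLL}. So $\psi=0$.

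Green's formula expresses the time derivative of the inner product of two solutions in terms of their Cauchy data. Applying it to $f$ and a translate of $f'$, we see that
\[
\big(e^{isH_j}u_j^f(t_0),\,u_j^{f'}(t_0)\big),\qquad0\leq s<t_0,
\]
does not depend on $j$. Hence $u_1^f(t_0)\mapsto u_2^f(t_0)$ extends to a unitary map $\mathcal W$, and $\mathcal We^{isH_1}=e^{isH_2}\mathcal W$. This holds first for $0\leq s<t_0$, and then for all $s$ by the group property.

The flux of $e^{isH_j}\psi$ on $\p M$ is a distribution which depends continuously on $\psi\in L^2(M)$. For $0<s<t_0$, the fluxes of $e^{isH_1}\psi$ and $e^{isH_2}\mathcal W\psi$ agree for a dense set of $\psi$. They therefore agree for all $\psi$, and then for all $s$. So the fluxes of $u_1^f$ and $u_2^f$ agree for all positive times. By the Laplace transform and analytic continuation, the elliptic D-to-N maps of $H_j-z$ agree for all $z$ outside the spectra. As $z\to+\infty$, their values on the function $1$ are asymptotic to $\sqrt z\,d\sigma_{g_j}$, so $d\sigma_{g_1}=d\sigma_{g_2}$. It follows that the wave operators $\p_t^2-H_j$ have the same D-to-N map for all times.

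By \cite[Theorem 1.1]{KOP}, this map determines a compact connected Riemannian manifold, a Hermitian connection and a symmetric potential, up to a unitary bundle isomorphism which covers an isometry and is the identity over the boundary. For the trivial line bundle, this gives a time-independent gauge transformation $G_0$ such that $G_0^*c_2=c_1$ on the stationary interval. On $[0,T]$, the systems $c_1$ and $G_0^*c_2$ have the same D-to-N map and satisfy \eqref{match}. The first case now applies.
\end{proof}

\end{document}
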